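\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rmk}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\aid}{\mathfrak{a}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\SL}{\mathrm{SL}}
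\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\hgt}{\mathrm{ht}}

\begin{document}

\title[Non-vanishing of triple product $L$-functions]{Non-vanishing of triple product \texorpdfstring{$L$}{L}-functions for almost all pairs of newforms of level \texorpdfstring{$Np^r$}{Npr}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight $k$ which is ordinary at $p$, and let $g$ and $h$ run over the newforms on $\Gamma_0(Np^r)$ of fixed weights $l$ and $m$, with $l+m\leq k$ and $Np$ prime to the level of $f$. We prove that $L(\frac12,f\times g\times h)\neq0$ for $100\%$ of the pairs $(g,h)$ as $r\to\infty$, with a power saving.

The vanishing pairs are cut out by an ideal in a big Hecke algebra. Hence either they are rare, or they contain a product of two sets of positive density. We exclude the second possibility by means of Ratner's theorem.
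\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

\subsection{Central values of triple product \texorpdfstring{$L$}{L}-functions}
Let $p$ be a prime number. We identify $\bar\Q_p$ with $\C$ through an isomorphism which stays fixed in the whole paper. The following data are also fixed:
\begin{itemize}
\item[(A)] a newform $f\in S_k(\Gamma_0(N_f))$ with $p\nmid N_f$;
\item[(B)] an integer $N\geq1$ prime to $pN_f$;
\item[(C)] two even integers $l,m\geq2$ with $l+m\leq k$.
\end{itemize}

\medskip
Let $\NN_l(r)$ be the set of newforms of weight $l$, trivial character and level dividing $Np^r$, and put $\NN_l=\bigcup_r\NN_l(r)$. The dimension formulas give $\#\NN_l(r)\asymp p^r$ for large $r$, and the forms of exact level $Np^r$ make up a positive proportion of this set. We call a subset of $\NN_l$ \emph{thin} if it has $O(p^{r/2})$ elements in $\NN_l(r)$.

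For $g\in\NN_l$ and $h\in\NN_m$, the triple product $L$-function $L(s,f\times g\times h)$ has degree $8$, and we normalize it to have centre $s=\frac12$. Under (A), (B) and (C), its root number is always $+1$. In a family with root number $+1$ one expects the central value to be non-zero for $100\%$ of the members. When the family is obtained by varying cusp forms, this expectation lies beyond the method of moments. Already in degree $2$, the theorem of Iwaniec--Sarnak \cite{IS2000} stops at $50\%$. We establish it for the family above when $f$ is ordinary.

\begin{teo}[cf. section \ref{final}]\label{main}
Assume that $a_p(f)$ is a $p$-adic unit.
\begin{itemize}
\item[(i)] Among the $\asymp p^{2r}$ pairs $(g,h)\in\NN_l(r)\times\NN_m(r)$, at most $O(p^{3r/2})$ satisfy
\[
L(\tfrac12,f\times g\times h)=0.
\]
\item[(ii)] For every $g\in\NN_l$ outside a thin set, the set of $h\in\NN_m$ with $L(\frac12,f\times g\times h)=0$ is thin.
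\end{itemize}
\end{teo}

For instance, one can take $f=\Delta$, $p=11$, $N=1$ and $l=m=2$. Nothing is assumed about the residual representations of $f$, $g$ and $h$, nor about the components of $g$ and $h$ at $p$. Almost all the forms $g$ and $h$ have infinite slope, and a positive proportion of them are supercuspidal at $p$.

\subsection{Products of thick sets}
A subset of $\NN_l$ will be called \emph{thick} if, roughly speaking, it accounts for a fixed positive share of the forms of each type at $p$ (cf. definition \ref{thick}). The proof of theorem \ref{main} has a $p$-adic half and an ergodic half.

In section \ref{ideal} we use the ordinarity of $f$ to show that the vanishing pairs form the zero set of an ideal in the completed tensor square of a big Hecke algebra. By the results of section \ref{iwasawa}, such a zero set obeys the bounds of theorem \ref{main}, unless it contains a product of two thick sets. The real difficulty is to rule this out. Since only central values are being interpolated, there is no point at which non-vanishing is automatic. Moreover, the Hecke algebra can have many components, and each pair of them has to be treated. This is the purpose of the next result, in which $f$ need not be ordinary and the two sets need not have any algebraic structure.

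\begin{teo}[cf. section \ref{proofrect}]\label{rect}
If $\FF\subseteq\NN_l$ and $\FF'\subseteq\NN_m$ are thick, then $L(\frac12,f\times g\times h)\neq0$ for some $(g,h)\in\FF\times\FF'$.
\end{teo}

The sum over $\FF\times\FF'$ of the squared periods against a vector $\phi$ in the representation of $f$ is the integral of $\bar\phi\otimes\phi$ against the product of two reproducing kernels. Almost nothing is known about these kernels away from the Hecke correspondences. However, if all the central values vanish, we are free to translate $\phi$ very far at $p$. Ratner's theorem then erases the unknown part of the integral. What remains can be expressed through local harmonic analysis, and it is positive.

\begin{rmk}
We indicate how these statements and their proofs relate to earlier work.
\begin{itemize}
\item[(i)] The published non-vanishing results that we know for triple products in the level aspect rest on exact first moments, as in Feigon--Whitehouse \cite{FW2010}. The number of non-zero values obtained in this way falls short of the size of the family by a power.
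\item[(ii)] When the varying object is a character of $p$-power conductor, generic non-vanishing in degrees $2$ and $4$ is due to Rohrlich \cite{Roh1984}, Vatsal \cite{Vat2002} and Cornut \cite{Cor2002}. The idea of bringing Ratner's theorem to bear on central values is Vatsal's. In \cite{Vat2002} and \cite{Cor2002} it is applied to finitely many orbits of CM points. Here it is applied under the integral sign, against an unknown measure.
\item[(iii)] Section \ref{ideal} is a version, at fixed weights, of Hida's construction of $p$-adic $L$-functions \cite{Hid1993}, which was developed for triple products in \cite{HT2001}, \cite{DR2014} and \cite{Hsi2021}. That the non-dominant factors may have arbitrary slope was observed by Loeffler \cite{Loe2023}, Fukunaga \cite{Fuk} and Marannino \cite{Mar2023}. As in \cite{Mar2023}, we obtain the ordinary projection of a family from those of its specializations.
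\item[(iv)] Lemma \ref{harris} is a variant of a theorem of Harris \cite{Har1979}. The use of such estimates to count automorphic forms goes back to Calegari--Emerton \cite{CE2009} and Marshall \cite{Mars2012}. Lemma \ref{QE} is a quantum ergodicity statement for Hecke operators, in the spirit of \cite{BLL2016}.
\item[(v)] We do not know how to remove the ordinarity assumption from theorem \ref{main}, and the implied constants are not effective. The bound in (i) cannot in general be lowered below $p^r$: if $l=m$ and $L(\frac12,f)=0$, then every pair $(g,g)$ is a vanishing pair.
\end{itemize}
\end{rmk}

\subsection*{Notation and conventions}
We write $G=\PGL_2$, $X=G(\Q)\backslash G(\A)$ and $G^p=G(\R)\times G(\A_f^p)$. We let $K^p\subset G(\A_f^p)$ be the usual subgroup of level $\Gamma_0(N)$. For $j\geq2$ we let $K_j$ be the kernel of $G(\Z_p)\to G(\Z/p^j)$. The group $K=K_2$ is uniform pro-$p$, and we put $d_j=[K:K_j]=p^{3(j-2)}$. Haar measures give volume $1$ to $K$, to $G(\Z_\ell)$ for $\ell\neq p$, and to $X$. We write $u(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$.

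The unitary cuspidal representation of $G(\A)$ generated by a newform $g$ of weight $l$ is $\pi_g=\bigotimes_v\pi_{g,v}$, and $\pi_g^\infty$ is its smooth finite part. Every $\pi_{g,v}$ is tempered, by Deligne. The component at infinity is the discrete series $D_l=D_l^+\oplus D_l^-$, and $v_l\in D_l^+$ is a unit vector of lowest weight.

We use the following consequence of the theorem of Harris--Kudla \cite{HK2004}. For $g\in\NN_l$ and $h\in\NN_m$,
\begin{equation}\label{HK}
L(\tfrac12,f\times g\times h)\neq0\iff\int_X\phi_1\phi_2\phi_3\neq0\ \text{ for some }\phi_1\in\pi_f,\ \phi_2\in\pi_g,\ \phi_3\in\pi_h.
\end{equation}
In general one has to allow periods on all quaternion algebras. In our case one of the three representations is unramified at each finite prime, so only the split algebra can occur.

Finally, $\OO\subset\bar\Q_p$ is the ring of integers of a large enough finite extension of $\Q_p$, containing the coefficients of $f$, with uniformizer $\varpi$ and residue field $\F$. Implied constants may depend on $p,f,N,l,m$.

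\section{Newforms of \texorpdfstring{$p$}{p}-power level and Iwasawa modules}\label{iwasawa}
In this section we estimate the size of Zariski closed sets of newforms, and then of Zariski closed sets of pairs.

\subsection{An estimate for Iwasawa modules}
Let $\mathbf K=K^e$ with $e\in\{1,2\}$. The ring $\Lambda=\OO[\![\mathbf K]\!]$ is a noetherian domain, and the rank of a $\Lambda$-module is taken over its skew field of fractions. The graded ring of $\F[\![\mathbf K]\!]$ for the powers of its maximal ideal is a polynomial ring $\F[x_1,\dots,x_{3e}]$ (cf. \cite[chapter 7]{DDMS1999}).

\begin{lemma}\label{harris}
Let $Q$ be a finitely generated $\Lambda$-module of rank $\rho$. Let $\mathbf K'=\prod_{i\leq e}K_{j_i}$, and let $W$ be a finite-dimensional continuous representation of $\mathbf K'$ over $\bar\Q_p$. Then
\[
\dim\Hom_{\OO[\![\mathbf K']\!]}(Q,W)=\Big(\rho+O\big(\textstyle\sum_ip^{-j_i}\big)\Big)\cdot[\mathbf K:\mathbf K']\cdot\dim W,
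\]
where the implied constant depends only on $Q$.
\begin{proof}
The formula is exact for free modules. There are maps $\Lambda^\rho\to Q$ and $Q\to\Lambda^\rho$ with torsion cokernels, so it suffices to prove the upper bound when $Q$ is torsion. By d\'evissage we may take $Q=\Lambda/\Lambda a$ with $a\neq0$. Dividing $a$ by $\varpi$ does not change the left-hand side, so we may assume that $a\notin\varpi\Lambda$.

The representation $W$ is defined over a finite extension of $\Q_p$ and has a stable lattice. Since $\mathbf K'$ is pro-$p$, the reduction of this lattice has only trivial composition factors. The left-hand side is therefore at most $\dim W$ times the dimension of $\F[\mathbf K/\mathbf K']/\F[\mathbf K/\mathbf K']a$. Passing to graded rings, the latter dimension is at most that of
\[
\F[x_1,\dots,x_{3e}]/(\mathrm{gr}\,a,\ x_1^{n_1},\dots,x_{3e}^{n_{3e}}),
\]
where the exponent is $p^{j_i-2}$ for the three variables of the $i$-th factor. Let $x^\alpha$ be the leading monomial of $\mathrm{gr}\,a$. This quotient is spanned by the monomials divisible neither by $x^\alpha$ nor by any $x_t^{n_t}$, and there are at most $[\mathbf K:\mathbf K']\sum_t\alpha_t/n_t$ of them.
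\end{proof}
\end{lemma}

\subsection{Thick sets and thin sets}
For $\FF\subseteq\NN_l$ put $W(\FF)=\bigoplus_{g\in\FF}(\pi_g^\infty)^{K^p}$. If $\sigma$ is a smooth irreducible representation of $K_j$, we let $\mu(\FF,\sigma)$ be its multiplicity in $W(\FF)$.

\begin{defi}\label{thick}
The set $\FF$ is \emph{thick} if there is $\delta>0$ such that $\mu(\FF,\sigma)\geq\delta\, d_j\dim\sigma$ for all large $j$ and all smooth irreducible representations $\sigma$ of $K_j$.
\end{defi}

Let $Y_j=X/\mathrm{PSO}_2(\R)K^pK_j$, a modular curve with $O(p^{2j})$ cusps. Let $M$ be the $\OO$-dual of the completed $H^1$ of the tower $(Y_j)$. It is a finitely generated $\OO[\![K]\!]$-module (cf. \cite[section 2]{Eme2006}). Let $\T$ be the closed $\OO$-subalgebra of $\mathrm{End}_{\OO[\![K]\!]}(M)$ generated by the double coset operators $T_\ell$ for $\ell\nmid Np$. It is commutative and compact.

Let $V_l$ be the irreducible algebraic representation of $G$ of dimension $l-1$ over $\bar\Q_p$. The completed $H^0$ is finite-dimensional, and $\mathfrak{sl}_2$ has no $H^1$ or $H^2$ with finite-dimensional coefficients. Hence Emerton's spectral sequence gives Hecke-equivariant isomorphisms
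\begin{equation}\label{control}
\Hom_{\OO[\![K_j]\!]}(M,V_l\otimes\sigma^\vee)\cong H^1(Y_j,V_l\otimes\sigma^\vee).
\end{equation}
By Eichler--Shimura, the parabolic subspace of the right-hand side is the sum of two copies of $\Hom_{K_j}(\sigma,W(\NN_l))$. Its codimension is $O(p^{2j}\dim\sigma)$. In particular, each $g\in\NN_l$ defines a continuous homomorphism $\lambda_g:\T\to\OO_g$, with $\OO_g\subset\bar\Q_p$ the ring of integers of a finite extension, such that $\lambda_g(T_\ell)=\ell^{1-l/2}a_\ell(g)$.

Let $\OO'\supseteq\OO$ be the ring of integers of a finite extension, and let $\aid$ be an ideal of $\T\otimes_\OO\OO'$. We let $\NN_l(\aid)$ be the set of $g\in\NN_l$ with $\lambda_g(\aid)=0$, and $\rk(\aid)$ the rank of $(M\otimes\OO')/\aid(M\otimes\OO')$. Lemma \ref{harris} and \eqref{control} give
\begin{equation}\label{mult}
2\mu(\NN_l(\aid),\sigma)=\big((l-1)\,\rk(\aid)+O_\aid(p^{-j})\big)\,d_j\dim\sigma.
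\end{equation}

To pass from multiplicities to numbers of newforms, let $j(g)$ be the least $j\geq2$ with $\pi_{g,p}^{K_j}\neq0$. We have
\begin{equation}\label{depth}
j(g)\leq\max(2,\lceil r/2\rceil)\ \text{ for }g\in\NN_l(r),\qquad\qquad\dim\pi_{g,p}^{K_{j(g)}}\gg p^{j(g)}.
\end{equation}
The first bound holds because a conjugate of $K_j$ lies in the subgroup of level $\Gamma_0(p^{2j})$. For the second, let $j=j(g)\geq4$. The closed normal subgroup of $G(\Z_p)$ generated by $u(p^{j-2})$ contains $K_{j-1}$. Hence $u(1)$ has an eigenvalue of order at least $p^{j-1}$ on $\pi_{g,p}^{K_j}$. Conjugating by diagonal matrices, we see that all roots of unity of that order are eigenvalues.

\begin{prop}\label{one}
If $\rk(\aid)>0$, then $\NN_l(\aid)$ is thick. If $\rk(\aid)=0$, then $\NN_l(\aid)$ is thin and $\dim W(\NN_l(\aid))^{K_j}=O_\aid(p^{2j})$.
\begin{proof}
The thickness and the dimension bound are cases of \eqref{mult}. By \eqref{depth}, the dimension bound leaves room for only $O_\aid(p^j)$ forms with $j(g)=j$. Summing over $j\leq\max(2,\lceil r/2\rceil)$ gives thinness.
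\end{proof}
\end{prop}

\subsection{Closed sets of pairs}
For an ideal $\LL$ of $\T\hat\otimes_\OO\T$, we let $Z(\LL)$ be the set of $(g,h)\in\NN_l\times\NN_m$ such that $\lambda_g\otimes\lambda_h:\T\hat\otimes_\OO\T\to\bar\Q_p$ kills $\LL$.

\begin{prop}\label{two}
Assume that $Z(\LL)$ contains no product of two thick sets. Then:
\begin{itemize}
\item[(i)] $Z(\LL)$ has $O_\LL(p^{3r/2})$ elements in $\NN_l(r)\times\NN_m(r)$;
\item[(ii)] for all $g$ outside a thin subset $\BB$ of $\NN_l$, the set $\{h\mid(g,h)\in Z(\LL)\}$ is thin.
\end{itemize}
\begin{proof}
Let $\mathbf D$ be the skew field of fractions of $\OO[\![K]\!]$. The length of $\mathbf D\otimes M$ over $\mathbf D\otimes_\OO\T$ is at most the rank of $M$. After enlarging $\OO$, we may thus assume that its composition factors remain simple under every finite extension of scalars. Let $\p_1,\dots,\p_s\subset\T$ be those annihilators of composition factors which satisfy $\rk(\p_i)>0$. We claim that
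\begin{equation}\label{primes}
\aid\subseteq\T\otimes\OO'\text{ and }\rk(\aid)>0\quad\Longrightarrow\quad\aid\subseteq\p_i\otimes\OO'\text{ for some }i.
\end{equation}
Indeed, $\mathbf D\otimes M\otimes\OO'$ then has a simple quotient killed by $\aid$. This quotient is the scalar extension of a composition factor, with annihilator $\p$ say. So $\aid\subseteq\p\otimes\OO'$, and the existence of the quotient shows that $\rk(\p)>0$.

\medskip
(ii) Let $\aid_i\subseteq\T$ be the ideal generated by the elements $(1\otimes\beta\lambda_h)(x)$, where $x\in\LL$, $h\in\NN_m(\p_i)$ and $\beta\in\Hom_\OO(\OO_h,\OO)$. By construction
\[
\NN_l(\aid_i)\times\NN_m(\p_i)\subseteq Z(\LL).
\]
The second factor is thick, so the first is not, and $\rk(\aid_i)=0$. By proposition \ref{one}, the set $\BB=\bigcup_i\NN_l(\aid_i)$ is thin and $\dim W(\BB)^{K_j}=O(p^{2j})$.

For $g\in\NN_l$, let $\LL_g\subseteq\OO_g\otimes\T$ be the ideal generated by $(\lambda_g\otimes1)(\LL)$. If $\rk(\LL_g)>0$, then $\LL_g\subseteq\OO_g\otimes\p_i$ for some $i$ by \eqref{primes}, and this implies $\lambda_g(\aid_i)=0$. Hence $\rk(\LL_g)=0$ for every $g\notin\BB$, so that $\NN_m(\LL_g)$ is thin. This proves (ii).

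\medskip
(i) Let $\rho$ be the rank of $Q=(M\hat\otimes M)/\LL(M\hat\otimes M)$ over $\OO[\![K\times K]\!]$. Let $n(j,j')$ be the dimension of the subspace of $H^1(Y_j,V_l)\otimes H^1(Y_{j'},V_m)$ killed by $\LL$. Lemma \ref{harris}, applied to $Q$, gives
\begin{equation}\label{njj}
n(j,j')=(l-1)(m-1)\big(\rho+O(p^{-j}+p^{-j'})\big)\,d_jd_{j'}.
\end{equation}
On the other hand, we can decompose the parabolic part of the first factor according to the newforms $g$. This yields
\[
n(j,j')\leq O(p^{2j}d_{j'})+2\sum_{g\in\NN_l}\dim(\pi_g^\infty)^{K^pK_j}\cdot\dim H^1(Y_{j'},V_m)[\LL_g].
\]
For fixed $j$ the sum is finite. Divide by $d_{j'}$ and let $j'\to\infty$. The terms with $g\notin\BB$ tend to $0$ by lemma \ref{harris}, and the others contribute $O(p^{2j})$. Hence $\rho=O(p^{-j})$ for all $j$, so $\rho=0$.

Now \eqref{njj} and \eqref{depth} show that $Z(\LL)$ contains $O(p^{j+2j'}+p^{2j+j'})$ pairs with $j(g)=j$ and $j(h)=j'$. We conclude by summing over $j,j'\leq\max(2,\lceil r/2\rceil)$.
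\end{proof}
\end{prop}

\section{The ideal of triple product \texorpdfstring{$p$}{p}-adic \texorpdfstring{$L$}{L}-functions}\label{ideal}
In this section, and only here, we use that $a_p(f)$ is a $p$-adic unit. We produce an ideal $\LL_f$ whose zero set consists exactly of the pairs with vanishing central value.

\subsection{Construction of the ideal}
Put $s=(k-l-m)/2$ and $\theta=q\frac d{dq}$. The Rankin--Cohen bracket
\[
[\xi_1,\xi_2]=\sum_{i=0}^s(-1)^i\binom{l+s-1}{s-i}\binom{m+s-1}{i}\,\theta^i\xi_1\cdot\theta^{s-i}\xi_2
\]
is defined for $q$-expansions over any ring. It sends a pair of cusp forms of weights $l$ and $m$ to a cusp form of weight $k$. For a newform $\xi$ we write $\xi^\flat=\sum_{(n,Np)=1}a_n(\xi)q^n$.

For $n$ prime to $Np$, let $T_n\in\T$ be the usual polynomial in the $T_\ell$, so that $\lambda_g(T_n)=n^{1-l/2}a_n(g)$. The series
\[
\boldsymbol g=\sum_{(n,Np)=1}n^{l/2-1}(T_n\otimes1)\,q^n,\qquad\boldsymbol h=\sum_{(n,Np)=1}n^{m/2-1}(1\otimes T_n)\,q^n
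\]
have coefficients in $\T\hat\otimes_\OO\T$, and they specialize to $g^\flat$ and $h^\flat$ under $\lambda_g\otimes\lambda_h$.

Let $d\geq1$ be prime to $Np$. Each form $[g^\flat,h^\flat(q^d)]$ lies in $S_k(\Gamma_0(N^3N_fdp^r))$ for some $r\geq1$. The image of Hida's projector $e^{\mathrm{ord}}=\lim_iU_p^{i!}$ on this space does not depend on $r$. We can thus choose a polynomial $t_d$ over $\OO$ in the weight $k$ Hecke operators at primes not dividing $NN_fdp$, acting on that image as a non-zero multiple of the projector $e_f$ onto the $\pi_f$-isotypic part. Both $t_d$ and $U_p$ act on $q$-expansions over any $\OO$-algebra by the usual formulas.

\begin{defi}
For $n\geq1$ and $d$ as above, let $x_{d,n}$ be a limit point, in the compact ring $\T\hat\otimes_\OO\T$, of the sequence
\[
a_n\big(t_d\,U_p^{i!}\,[\boldsymbol g,\boldsymbol h(q^d)]\big),\qquad i\geq1.
\]
We let $\LL_f$ be the ideal generated by all the $x_{d,n}$.
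\end{defi}

By continuity, $(\lambda_g\otimes\lambda_h)(x_{d,n})$ is the $n$-th coefficient of $t_de^{\mathrm{ord}}[g^\flat,h^\flat(q^d)]$. Therefore
\begin{equation}\label{zeroset}
(g,h)\in Z(\LL_f)\iff e^{\mathrm{ord}}e_f[g^\flat,h^\flat(q^d)]=0\ \text{ for all $d$ prime to $Np$}.
\end{equation}

\subsection{Comparison with the central values}
We begin with a local statement.

\begin{lemma}\label{kirillov}
Let $\pi_2,\pi_3$ be smooth irreducible tempered representations of $G(\Q_\ell)$, realized in their Kirillov models, and let $\chi$ be a unitary unramified character of $\Q_\ell^\times$. Let $\beta$ be a non-zero linear form on $\pi_2\otimes\pi_3$ such that
\[
\beta\big(\left(\begin{smallmatrix}y&t\\0&1\end{smallmatrix}\right)w\big)=\chi(y)|y|^{1/2}\beta(w)\qquad\text{for all }y,t,w.
\]
Then $\beta(\mathbf 1_{\Z_\ell^\times}\otimes\mathbf 1_{\Z_\ell^\times})\neq0$.
\begin{proof}
Each $\pi_i$ is an extension of its Jacquet module $J_i$ by $\mathcal S=C_c^\infty(\Q_\ell^\times)$. The spaces $\mathcal S\otimes J_3$ and $J_2\otimes\mathcal S$ have no coinvariants under the unipotent subgroup. By temperedness, the characters of the diagonal torus which occur in $J_2\otimes J_3$ have absolute value $|y|^c$ with $c\geq1$. It follows that $\beta$ is non-zero on $\mathcal S\otimes\mathcal S$.

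The map $w_2\otimes w_3\mapsto w_2(y)w_3(-y)$ identifies the unipotent coinvariants of $\mathcal S\otimes\mathcal S$ with $\mathcal S$. So on $\mathcal S\otimes\mathcal S$ the form $\beta$ is a non-zero multiple of $\int w_2(y)w_3(-y)\chi(y)^{-1}|y|^{-1/2}d^\times y$, and the lemma follows.
\end{proof}
\end{lemma}

\begin{prop}\label{interp}
A pair $(g,h)$ lies in $Z(\LL_f)$ if and only if $L(\frac12,f\times g\times h)=0$.
\begin{proof}
The bracket followed by $e_f$ defines a $G(\A_f)$-equivariant map $B:\pi_g^\infty\otimes\pi_h^\infty\to\pi_f^\infty$. Recall that $D_a^\pm\otimes D_b^\pm=\bigoplus_{i\geq0}D_{a+b+2i}^\pm$, the vectors of extreme weight being given by the Rankin--Cohen brackets. In any triple of vectors from $D_k^\pm$, $D_l^\pm$, $D_m^\pm$, two have the same sign. As $k\geq l+m$, we deduce that the period in \eqref{HK} is non-zero exactly when $B\neq0$. In view of \eqref{zeroset}, it remains to assume $B\neq0$ and to find $d$ with $e^{\mathrm{ord}}B(g^\flat\otimes h^\flat(q^d))\neq0$.

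Local invariant trilinear forms are unique up to scalars, by Prasad \cite{Pra1990}. Hence $B=\bigotimes_\ell B_\ell$, where each $B_\ell:\pi_{g,\ell}\otimes\pi_{h,\ell}\to\pi_{f,\ell}$ is surjective. The forms $g^\flat$ and $h^\flat$ are pure tensors. Their components are $\mathbf 1_{\Z_\ell^\times}$ at $\ell\mid Np$, and spherical vectors $w_\ell$ and $w'_\ell$ elsewhere.

Let $\ell\nmid Np$. By the Cartan decomposition, the vectors $w_\ell\otimes\mathrm{diag}(\ell^{-i},1)w'_\ell$ with $i\geq0$ generate $\pi_{g,\ell}\otimes\pi_{h,\ell}$. So $B_\ell$ is non-zero on one of them, say for $i=i_\ell$, and we can take $i_\ell=0$ for almost all $\ell$. We put $d=\prod_\ell\ell^{i_\ell}$.

Let $\ell\mid Np$. Then $\pi_{f,\ell}$ is unramified. For either Satake parameter $\chi(\ell)$ of $\pi_{f,\ell}$ there is a non-zero linear form $\eta_\ell$ on $\pi_{f,\ell}$ which transforms under the Borel subgroup by $\chi(y)|y|^{1/2}$. By lemma \ref{kirillov},
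\[
\eta_\ell\big(B_\ell(\mathbf 1_{\Z_\ell^\times}\otimes\mathbf 1_{\Z_\ell^\times})\big)\neq0.
\]
At $\ell=p$ we choose $\chi$ so that $\alpha=p^{(k-1)/2}\chi(p)$ is the unit root of the Hecke polynomial of $f$. Then $\eta_p\circ U_p=\alpha\,\eta_p$, so that $\eta_p\circ e^{\mathrm{ord}}=\eta_p$. Thus every local component of $e^{\mathrm{ord}}B(g^\flat\otimes h^\flat(q^d))$ is non-zero.
\end{proof}
\end{prop}

\section{Non-vanishing on products of thick sets}
In this section we prove theorem \ref{rect}. The only element of $G(\Q)$ with trivial component at $p$ is the identity. Hence the map $(x,a)\mapsto(x,xa)$ from $X\times G^p$ to $X\times X$ is injective, and we denote its image by $\GG$. This $\sigma$-compact set plays the role of the union of the Hecke correspondences.

\subsection{Far translates of \texorpdfstring{$f$}{f}}
For a cusp form $\phi\in\pi_f$ and an integer $e\geq0$, put
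\begin{equation}\label{Phi}
\Phi_e(x,y)=\int_K p^{-e}\int_{p^{-e}\Z_p}\phi(x\kappa u(t))\,\overline{\phi(y\kappa u(t))}\,dt\,d\kappa.
\end{equation}
These functions are continuous on $X\times X$, tend to $0$ at infinity, and are bounded independently of $e$.

Let $H=\SL_2(\R)\times\SL_2(\Q_p)$ and $U=\{u(t)\mid t\in\Q_p\}$. We need the following case of Ratner's equidistribution theorem \cite[theorems 2 and 3]{Rat1995}. Let $\Gamma_1,\Gamma_2$ be lattices in $H$, and let $U$ act diagonally on $\Gamma_1\backslash H\times\Gamma_2\backslash H$. Then the averages over $t\in p^{-e}\Z_p$ along the orbit of the base point converge, as $e\to\infty$, to the invariant probability measure on the orbit of a closed subgroup $L\subseteq H\times H$. This subgroup contains the diagonal copy of $U$, and $L\cap(\Gamma_1\times\Gamma_2)$ is a lattice in $L$.

\begin{lemma}\label{ratner}
If $(x,y)\notin\GG$, then $\Phi_e(x,y)\to0$ as $e\to\infty$.
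\begin{proof}
Lift $x$ and $y$ to $G(\A)$, and let $J\subset G(\A_f^p)$ be a compact open subgroup fixing $\phi$. By strong approximation, $H$ has finitely many orbits on $X/J$, all of them open. For $z\in G(\A)$, with component $z_S$ in $G(\R)\times G(\Q_p)$, the stabilizer of the point $z$ is commensurable with $z_S^{-1}\Gamma z_S$, where $\Gamma=\SL_2(\Z[1/p])$. The group $U$ acts ergodically on each $H$-orbit.

Call a point generic if its $U$-orbit equidistributes in its $H$-orbit. The generic points form a set of full measure, which is stable under $\SL_2(\R)$ and under the upper triangular subgroup of $G(\Q_p)$. It follows that $x\kappa$ and $y\kappa$ are generic for almost all $\kappa\in K$. Since $(x,y)\notin\GG$, none of the countably many elements $x_p^{-1}\gamma y_p$ with $\gamma\in G(\Q)$ is trivial, so each fixes at most two points of $\mathbb P^1(\Q_p)$. Therefore almost all $\kappa$ also satisfy
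\begin{equation}\label{avoid}
\kappa^{-1}x_p^{-1}\gamma y_p\kappa\notin U\qquad\text{for all }\gamma\in G(\Q).
\end{equation}
By dominated convergence, it suffices to show that the inner average in \eqref{Phi} tends to $0$ for such a $\kappa$.

Apply Ratner's theorem to the stabilizers $\Gamma_1$ of $x\kappa$ and $\Gamma_2$ of $y\kappa$. The inner average tends to $\int\phi\otimes\bar\phi\,d\lambda$, where $\lambda$ is the invariant measure on an $L$-orbit. By genericity, the marginals of $\lambda$ are the $H$-invariant measures. The two projections of $L$ thus have positive Haar measure in $H$. They are then open subgroups containing $U$, hence equal to $H$. Consequently $L\cap(H\times1)$ and $L\cap(1\times H)$ are normal in $H$.

Suppose that one of them is not central. Then it contains $\SL_2(\R)$ or $\SL_2(\Q_p)$. This factor has no invariant vector in $\pi_f$, so convex combinations of translates of $\phi$ under it tend to $0$ in $L^2(X)$. As $\lambda$ is invariant under the same translations in one variable, we get $\int\phi\otimes\bar\phi\,d\lambda=0$.

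Suppose that both are central. Then, modulo the centre, $L$ is the graph of a continuous automorphism, which has the form $z\mapsto c^{-1}zc$ with $c\in G(\R)\times G(\Q_p)$. The component $c_p$ centralizes $U$, so $c_p\in U$. The lattice condition makes $c^{-1}\Gamma_1c$ commensurable with $\Gamma_2$. Hence $(x\kappa)_S\,c\,(y\kappa)_S^{-1}$ lies in the commensurator of $\Gamma$, which is $G(\Q)$. This contradicts \eqref{avoid}.
\end{proof}
\end{lemma}

\subsection{Reproducing kernels near the Hecke correspondences}\label{kernels}
Fix a subset $\FF\subseteq\NN_l$. Let $(\phi_i)$ be an orthonormal basis of the subspace $W_n=v_l\otimes W(\FF)^{K_n}$ of $L^2(X)$. For $x,y\in X$ and $z\in G(\A)$, put
\[
P_n(x,y)=\sum_i\phi_i(x)\overline{\phi_i(y)},\qquad F_n(x,z)=d_n^{-1/2}P_n(x,xz),\qquad F_n^0(z)=\int_XF_n(x,z)\,dx.
\]
We have
\begin{equation}\label{bergman}
\int_X|P_n(x,y)|^2dy=P_n(x,x)\leq C_0\,d_n,
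\end{equation}
with $C_0$ independent of $x$ and $n$. The inequality says that the supremum norm of a weight $l$ cusp form on $Y_n$ is bounded by a constant times its unnormalized Petersson norm. To see this, note that $Y_n$ covers $Y_2$, so its injectivity radius is uniformly bounded below outside the standard neighbourhoods of its cusps. There the bound follows from the mean value inequality. It extends into those neighbourhoods by the Schwarz lemma in the local parameter at the cusp.

Let $\hgt(x)$ be the imaginary part of the image of $x$ in the standard fundamental domain for $\SL_2(\Z)$. The set $\{\hgt>Y\}$ has volume $O(1/Y)$. For a compact set $Z\subset G(\A)$, the fibres of the map $z\mapsto xz$ on $Z$ have $O_Z(\hgt(x))$ elements. So \eqref{bergman} gives
\begin{equation}\label{bessel}
\int_Z|F_n(x,z)|^2dz\ \leq\ \begin{cases}O_Z(\hgt(x))&\text{always},\\ C_0&\text{if $z\mapsto xz$ is injective on $Z$}.\end{cases}
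\end{equation}
If $D\subset X$ and $\Omega\subset G^p$ are compact, the second case applies to $Z=\Omega K_j$ and all $x\in D$ once $j$ is large, because $G(\Q)$ is discrete and meets $G^p$ trivially.

\begin{lemma}\label{QE}
For all compact sets $D\subset X$ and $\Omega\subset G^p$,
\[
\lim_{j\to\infty}\ \sup_n\int_D\int_{\Omega K_j}|F_n(x,z)-F_n^0(z)|^2\,dz\,dx=0.
\]
\begin{proof}
Enlarging $\Omega$, we may assume that it is the product of $\prod_{\ell\notin S}G(\Z_\ell)$ with a compact set at the remaining places, for a finite set of primes $S$ containing the divisors of $Np$. We view $F(x)=F_n(x,\cdot)$ as a function on $X$ with values in $L^2(\Omega K_j)$. It is right invariant under $G(\Z_\ell)$ for $\ell\notin S$.

For $\ell\notin S$, let $C_\ell$ and $C'_\ell$ be the double cosets of $\mathrm{diag}(\ell,1)$ and $\mathrm{diag}(\ell^2,1)$ under $G(\Z_\ell)$. Their volumes are $\ell+1$ and $\ell(\ell+1)$. Let $A_\ell$ be the operator of averaging right translates over $C_\ell$. It is self-adjoint and preserves $W_n$, so it has the same effect on either variable of $P_n$. We compare the result of applying $A_\ell$ once in each variable with that of applying it twice in the second variable. After evaluating at $(x,xz)$ and multiplying by $\ell+1$, this gives
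\[
A_\ell F_n(x,z)+\frac1{\ell+1}\int_{C_\ell}\int_{t^{-1}C_\ell\cap C'_\ell}F_n(xt,t'z)\,dt'\,dt=F_n(x,z)+\frac1{\ell+1}\int_{C'_\ell}F_n(x,t'z)\,dt',
\]
where $A_\ell$ acts on the variable $x$ of $F_n$. The set $t^{-1}C_\ell\cap C'_\ell$ has volume $\ell$, and a given $t'\in C'_\ell$ belongs to it for a proportion $1/(\ell+1)$ of the $t\in C_\ell$. If $D'$ contains $D$ and $DC_\ell$, the Cauchy--Schwarz inequality therefore yields
\begin{equation}\label{almostinv}
\|F-A_\ell F\|_{L^2(D)}\leq2\varepsilon_\ell,\qquad\text{where}\quad\varepsilon_\ell^2=\int_{D'}\int_{C'_\ell\Omega K_j}|F_n(x,z)|^2dz\,dx.
\end{equation}

There are finitely many quadratic characters $\chi$ unramified outside $S\cup\{\infty\}$. For suitable and arbitrarily large $R$, choose a set $\mathcal P$ of $R$ primes outside $S$, all greater than $R$, with $\sum_{\ell\in\mathcal P}\chi(\ell)=0$ for each such $\chi\neq1$. Let $A=R^{-1}\sum_{\ell\in\mathcal P}A_\ell$. By the bound of Gelbart--Jacquet \cite{GJ1978}, the norm of $A_\ell$ on the orthogonal complement of the characters in $L^2(X)$ is at most $2\ell^{-1/4}$. Hence, on functions unramified outside $S$, the operator $A$ differs from the projection onto the constants by at most $2R^{-1/4}$ in norm. The same holds for functions with values in a Hilbert space.

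Take $D'=\{\hgt\leq Y\}$, with $Y\geq R$ so large that $D'$ contains $D$ and every $DC_\ell$ for $\ell\in\mathcal P$. The sets $C'_\ell\Omega K_j$ are disjoint. So for $j$ large in terms of these choices, \eqref{bessel} gives
\[
\sum_{\ell\in\mathcal P}\varepsilon_\ell^2\leq C_0,\qquad\|F\|^2_{L^2(D')}\leq C_0,\qquad\int_{X\setminus D'}\|F(x)\|\,dx=O_\Omega(Y^{-1/2}).
\]
On $D$ we have $AF=A(F\mathbf 1_{D'})$. Using \eqref{almostinv} and then these three bounds in turn, we obtain in $L^2(D)$
\[
F=A(F\mathbf 1_{D'})+O(R^{-1/2})=\int_{D'}F+O(R^{-1/4})=F_n^0+O_\Omega(R^{-1/4}).
\]
The estimate is uniform in $n$, and $R$ is arbitrarily large.
\end{proof}
\end{lemma}

\subsection{Positivity of the local contribution}
Let $\omega_l(a)=\langle v_l,av_l\rangle$ for $a\in G(\R)$.

\begin{defi}
A function $\psi$ on $G^p$ has \emph{weight $l$} if $\psi=\omega_l\otimes\psi_0$, where $\psi_0$ is a positive definite function on $G(\A_f^p)$ which is bi-invariant under $K^p$.
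\end{defi}

\begin{lemma}\label{positive}
Let $\psi$ and $\psi'$ be non-zero square-integrable functions of weights $l$ and $m$. For $b\in G^p$ and $\phi\in\pi_f$, put
\[
I(b,\phi)=\int_{G^p}\psi(a)\,\psi'(b^{-1}ab)\,\overline{\langle\phi,a\phi\rangle}\,da.
\]
Then $I$ is continuous, non-negative and not identically zero.
\begin{proof}
Continuity follows from the Cauchy--Schwarz inequality. Products and complex conjugates of positive definite functions are positive definite. The Fourier transform of a square-integrable positive definite function is a field of positive operators (cf. \cite[sections 13.8 and 18.8]{Dix1977}). So the Plancherel formula gives $I\geq0$.

If $\phi$ is a pure tensor, $I$ is the product of an archimedean and a finite integral, and we treat them separately. By the Schur orthogonality relations, the archimedean integral is non-zero for some $\phi_\infty$ as soon as $v_l\otimes b_\infty v_m$ has a non-zero component in a copy of $D_k$. These vectors generate $D_l\otimes D_m$, which contains $D_k$ by (C). So the archimedean integral is not identically zero.

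\medskip
Let $\mathcal H$ and $\mathcal H'$ be the cyclic representations of $G(\A_f^p)$ attached to $\psi_0$ and $\overline{\psi'_0}$, and let $v'$ be the cyclic vector of $\mathcal H'$. Both are contained in the regular representation. Let $\mathcal R$ be the tensor product of $\mathcal H'$ with $\bigotimes_{\ell\neq p}\pi_{f,\ell}$, which is contained in a multiple of the regular representation. Let $\Sigma$ and $\Sigma'$ be the spectral supports of $\mathcal H$ and $\mathcal R$. These are subsets of the tempered dual, defined up to sets of Plancherel measure zero. The set $\Sigma$ has positive measure, and it lies in the set $\mathcal Y=\prod_{\ell\neq p}\mathcal Y_\ell$ of tempered representations with a $K^p$-fixed vector. On $\mathcal Y$ the Plancherel measure is a finite product measure.

Assume that the finite integral is identically zero. It equals $\int\mathrm{tr}\big(\Psi(\pi)\Psi_w(\pi)\big)d\pi$, where $\Psi$ is the Fourier transform of $\psi_0$, and $\Psi_w$ is that of the diagonal matrix coefficient of $w=bv'\otimes\phi\in\mathcal R$. By positivity, $\Psi(\pi)\Psi_w(\pi)=0$ almost everywhere. The translates of $w$ have the same shape as $w$, so $\Psi(\pi)\pi(a)\Psi_w(\pi)=0$ for all $a$. By irreducibility, $\Psi_w$ vanishes almost everywhere on $\Sigma$. The vectors $w$ generate $\mathcal R$, so $\Sigma\cap\Sigma'$ is null. We reach a contradiction by showing that $\Sigma'$ contains almost all of $\mathcal Y$.

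\medskip
Let $\ell\neq p$, let $B_\ell\subset G(\Q_\ell)$ be the upper triangular subgroup, and let $\vartheta$ be a non-trivial character of its unipotent radical $U_\ell$. By the theory of the Kirillov model, every infinite-dimensional irreducible unitary representation $\tau$ of $G(\Q_\ell)$ restricts to $\Ind_{U_\ell}^{B_\ell}\vartheta$ on $B_\ell$. For a unitary character $\chi$ of $B_\ell$ we deduce that
\[
\big(\Ind_{B_\ell}^{G(\Q_\ell)}\chi\big)\otimes\tau\ \cong\ \Ind_{U_\ell}^{G(\Q_\ell)}\vartheta=:\mathcal W_\ell,
\]
independently of $\chi$ and $\tau$. Integrating over the $\tau$ in the regular representation shows that $\mathcal W_\ell$ is quasi-equivalent to the regular representation.

The representation $\mathcal H'$ is a direct integral of members $\pi'$ of $\mathcal Y$. By (B), at every prime $\ell\neq p$ one of $\pi'_\ell$ and $\pi_{f,\ell}$ is a tempered unramified representation, so $\pi'_\ell\otimes\pi_{f,\ell}\cong\mathcal W_\ell$. Hence, for each finite set $S$ of primes different from $p$, the representation $\mathcal R$ is the external tensor product of $\bigotimes_{\ell\in S}\mathcal W_\ell$ with a representation $\mathcal R^S$ of the remaining factors. Up to a null set, membership in $\Sigma'$ is thus independent of any finite number of coordinates. By Kolmogorov's zero-one law, $\Sigma'\cap\mathcal Y$ is null or conull in $\mathcal Y$. It is not null, because for large $S$ the representation $\mathcal R^S$ has a non-zero spherical vector.
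\end{proof}
\end{lemma}

\subsection{Proof of theorem \ref{rect}}\label{proofrect}
Let $\FF$ and $\FF'$ be thick, and assume that the central value vanishes on all of $\FF\times\FF'$. We use the notation of section \ref{kernels} for $\FF$, and the same notation with a prime for $\FF'$.

\medskip
\emph{Step 1: a limiting law.} We have $d_n^{1/2}F_n^0(z)=\sum_i\langle\phi_i,z\phi_i\rangle$. For $n\geq j$, the decomposition of $W_n$ under $K_j$ gives
\[
d_n^{1/2}F_n^0(a\kappa)=d_j\sum_\sigma\dim\sigma\cdot\overline{\mathrm{tr}\,\sigma(\kappa)}\cdot\psi_\sigma(a)\qquad(a\in G^p,\ \kappa\in K_j).
\]
Here $\sigma$ runs over the irreducible representations of $K_j/K_n$, and $\psi_\sigma$ is a function of weight $l$ with $\psi_\sigma(1)=\mu(\FF,\sigma)/(d_j\dim\sigma)$. By thickness and by \eqref{mult} for $\aid=0$, there are constants $\delta,C>0$ such that $\psi_\sigma(1)$ and $\psi'_\sigma(1)$ lie in $[\delta,C]$ whenever $j$ is large. The pairs $(\psi_\sigma,\psi'_{\sigma^\vee})$ therefore stay in the space $\mathcal C$ of pairs of functions of weights $l$ and $m$ whose values at $1$ lie in $[\delta,C]$. This space is compact and metrizable for locally uniform convergence.

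Give $\sigma$ the probability $(\dim\sigma)^2d_j/d_n$, and let $\E_{j,n}$ denote expectation for the resulting law on $\mathcal C$. Orthogonality of characters gives, for $a,a'\in G^p$,
\begin{equation}\label{parseval}
\int_{K_j}F_n^0(a\kappa)F_n'^{\,0}(a'\kappa)\,d\kappa=\E_{j,n}\big[\psi(a)\psi'(a')\big],\qquad\int_{K_j}|F_n^0(a\kappa)|^2d\kappa=\E_{j,n}\big[|\psi(a)|^2\big].
\end{equation}
Restrict $n$ to a subsequence along which these laws converge for every large $j$. Then restrict $j$ to a subsequence along which the limits converge to a law on $\mathcal C$, with expectation $\E$.

Apply lemma \ref{QE} and \eqref{bessel} with a set $D$ of volume at least $\frac12$. Together with \eqref{parseval}, they give $\E\int_\Omega|\psi|^2\leq2C_0$ for every compact $\Omega$. The same argument applies to $\psi'$. Hence $\E\|\psi\|_2^2$ and $\E\|\psi'\|_2^2$ are finite, and almost surely the pair $(\psi,\psi')$ satisfies the hypotheses of lemma \ref{positive}.

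\medskip
\emph{Step 2: a limiting measure.} Fix $b\in G^p$, and consider the complex measures
\[
\nu_n=d_n^{-1}P_n(x,y)\,P'_n(xb,yb)\,dx\,dy
\]
on $X\times X$. Their total variations are bounded, by \eqref{bergman}. Along a further subsequence they converge to a finite complex measure $\nu$, when tested against continuous functions tending to $0$ at infinity. We claim that, in the coordinates $(x,a)$ on $\GG$,
\begin{equation}\label{restriction}
\nu|_\GG=\E\big[\psi(a)\psi'(b^{-1}ab)\big]\,dx\,da.
\end{equation}

Let $\varphi\in C_c(X\times G^p)$. For large $j$, the map $(x,a,\kappa)\mapsto(x,xa\kappa)$ is injective on $\mathrm{supp}(\varphi)\times K_j$. We can thus define $\varphi_j\in C_c(X\times X)$ to be $\varphi(x,a)$ at the image of such a triple, and $0$ elsewhere. As $j\to\infty$, the functions $\varphi_j$ converge pointwise and boundedly to the function equal to $\varphi$ on $\GG$ and to $0$ off $\GG$. Therefore
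\[
\int_\GG\varphi\,d\nu=\lim_j\lim_n\int_X\int_{G^p}\int_{K_j}\varphi(x,a)\,F_n(x,a\kappa)\,F'_n(xb,b^{-1}ab\,\kappa)\,d\kappa\,da\,dx.
\]
By lemma \ref{QE}, \eqref{bessel} and the Cauchy--Schwarz inequality, the double limit is unchanged if we replace $F_n$ and $F'_n$ by $F_n^0$ and $F_n'^{\,0}$. Now \eqref{restriction} follows from \eqref{parseval}.

\medskip
\emph{Step 3: the contradiction.} Let $\phi\in\pi_f$ be a cusp form, and let $\Phi_e$ be as in \eqref{Phi}. Expanding the kernels, we see that $\int\overline{\Phi_e}\,d\nu_n$ is an average, over elements $z=\kappa u(t)$, of the quantities
\[
d_n^{-1}\sum_{i,i'}\Big|\int_X\phi_i(x)\,\phi'_{i'}(xb)\,\overline{\phi(xz)}\,dx\Big|^2.
\]
All of them vanish, by \eqref{HK}. Hence $\int\overline{\Phi_e}\,d\nu=0$ for every $e$.

By lemma \ref{ratner} and dominated convergence, the part of this integral over the complement of $\GG$ tends to $0$ as $e\to\infty$. For $a\in G^p$ we have $\int_X\Phi_e(x,xa)\,dx=\langle\phi,a\phi\rangle$, since $a$ commutes with $G(\Q_p)$. By \eqref{restriction}, the part over $\GG$ therefore equals $\E[I(b,\phi)]$ for every $e$. We conclude that $\E[I(b,\phi)]=0$.

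Since $I\geq0$, it follows that almost surely $I(b,\phi)=0$ for all $(b,\phi)$ in a countable dense subset of $G^p\times\pi_f$. By continuity, $I$ is then identically zero. This contradicts lemma \ref{positive}.\qed

\section{Generic non-vanishing}\label{final}
In this section we combine the previous results, assuming that $a_p(f)$ is a $p$-adic unit.

\subsection{Proof of theorem \ref{main}}
By proposition \ref{interp}, the set of pairs $(g,h)$ with $L(\frac12,f\times g\times h)=0$ is $Z(\LL_f)$. By theorem \ref{rect}, it contains no product of two thick sets. Both assertions now follow from proposition \ref{two}.\qed

\subsection{A corollary}
Because the exceptional pairs have density zero, the theorem applies to several forms $f$ at the same time. It can also be read as a statement about products of cusp forms.

\begin{cor}
Let $k\geq l+m$, and let $N_0$ be prime to $Np$. All but $O_{k,N_0}(p^{3r/2})$ of the pairs $(g,h)\in\NN_l(r)\times\NN_m(r)$ have the following property. For every $p$-ordinary newform $f$ of weight $k$, trivial character and level dividing $N_0$, one has $L(\frac12,f\times g\times h)\neq0$, and some bracket $[g^\flat,h^\flat(q^d)]$ has a non-zero $\pi_f$-isotypic component.
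\begin{proof}
There are finitely many such $f$. Apply theorem \ref{main} to each of them, and use proposition \ref{interp} together with \eqref{zeroset}.
\end{proof}
\end{cor}

\begin{thebibliography}{DDMS99}

\bibitem[BLL16]{BLL2016} S. Brooks, E. Le Masson and E. Lindenstrauss, \emph{Quantum ergodicity and averaging operators on the sphere}, Int. Math. Res. Not. (2016).

\bibitem[CE09]{CE2009} F. Calegari and M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).

\bibitem[Cor02]{Cor2002} C. Cornut, \emph{Mazur's conjecture on higher Heegner points}, Invent. Math. 148 (2002).

\bibitem[DR14]{DR2014} H. Darmon and V. Rotger, \emph{Diagonal cycles and Euler systems I: a $p$-adic Gross--Zagier formula}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[Dix77]{Dix1977} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

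\bibitem[DDMS99]{DDMS1999} J. Dixon, M. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, second edition, Cambridge University Press, 1999.

\bibitem[Eme06]{Eme2006} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).

\bibitem[FW10]{FW2010} B. Feigon and D. Whitehouse, \emph{Exact averages of central values of triple product $L$-functions}, Int. J. Number Theory 6 (2010).

\bibitem[Fuk]{Fuk} K. Fukunaga, \emph{Triple product $p$-adic $L$-function attached to $p$-adic families of modular forms}, arXiv preprint.

\bibitem[GJ78]{GJ1978} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).

\bibitem[Har79]{Har1979} M. Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. 39 (1979); correction, ibid. 121 (2000).

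\bibitem[HK04]{HK2004} M. Harris and S. Kudla, \emph{On a conjecture of Jacquet}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins University Press, 2004.

\bibitem[HT01]{HT2001} M. Harris and J. Tilouine, \emph{$p$-adic measures and square roots of special values of triple product $L$-functions}, Math. Ann. 320 (2001).

\bibitem[Hid93]{Hid1993} H. Hida, \emph{Elementary theory of $L$-functions and Eisenstein series}, Cambridge University Press, 1993.

\bibitem[Hsi21]{Hsi2021} M.-L. Hsieh, \emph{Hida families and $p$-adic triple product $L$-functions}, Amer. J. Math. 143 (2021).

\bibitem[IS00]{IS2000} H. Iwaniec and P. Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. 120 (2000).

\bibitem[Loe23]{Loe2023} D. Loeffler, \emph{$p$-adic $L$-functions in universal deformation families}, Ann. Math. Qu\'ebec 47 (2023).

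\bibitem[Mar23]{Mar2023} L. Marannino, \emph{Generalized triple product $p$-adic $L$-functions and rational points on elliptic curves}, arXiv preprint, 2023.

\bibitem[Mars12]{Mars2012} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\mathrm{GL}_2$}, Ann. of Math. 175 (2012).

\bibitem[Pra90]{Pra1990} D. Prasad, \emph{Trilinear forms for representations of $\mathrm{GL}(2)$ and local $\varepsilon$-factors}, Compositio Math. 75 (1990).

\bibitem[Rat95]{Rat1995} M. Ratner, \emph{Raghunathan's conjectures for Cartesian products of real and $p$-adic Lie groups}, Duke Math. J. 77 (1995).

\bibitem[Roh84]{Roh1984} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984).

\bibitem[Vat02]{Vat2002} V. Vatsal, \emph{Uniform distribution of Heegner points}, Invent. Math. 148 (2002).

\end{thebibliography}

\end{document}
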